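\documentclass[oneside,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\calC}{\mathcal C}
\newcommand{\calN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\rs}{\rightsquigarrow}
\newcommand{\rD}{{\rm D}}
\newcommand{\rS}{{\rm S}}
\newcommand{\rU}{{\rm U}}
\DeclareMathOperator{\Var}{Var}

\makeatletter
\renewcommand\paragraph{\@startsection{paragraph}{4}{\z@}{.4\linespacing\@plus.4\linespacing}{-.5em}{\normalfont\bfseries}}
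\makeatother

\title{No percolation at criticality in $k$-neighbor graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the $2dp$-neighbor graph on $\Z^d$, each vertex sends arrows to a uniformly chosen set of $\lfloor2dp\rfloor$ or $\lceil2dp\rceil$ of its neighbors. We prove that in every dimension $d\ge2$ there is no infinite cluster at the critical point, whether clusters are taken in the forward, the strong or the undirected sense. The forward and undirected percolation functions are continuous on all of $[0,1]$, and the forward and strong thresholds coincide. The model violates the Harris--FKG inequality, and the Kozma--Nitzan inequality, which settled the Bernoulli case, is false for directed graphs. We replace both by a gluing theorem, proved by following a potential along the exploration of a cluster. The same theorem shows that the critical nearest-neighbor SIR epidemic on $\Z^d$ dies out.
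\end{abstract}

\maketitle

\section{Introduction}
Let each vertex of $\Z^d$ draw arrows to $k$ of its $2d$ neighbors, chosen uniformly and independently of the other vertices. This is the $k$-neighbor graph of Jahnel, K\"oppl, Lodewijks and T\'obi\'as~\cite{JKLT}, modeled on the continuum graphs of~\cite{HM96}. Interpolating between consecutive values of $k$ gives the $2dp$-neighbor graph of~\cite{CHJK24}, in which each arrow is present with probability $p$. One arrow per vertex does not produce an infinite cluster~\cite{JKLT}, while two arrows do~\cite{CHJK24,LXZ26}. Coupier, Henry, Jahnel and K\"oppl~\cite{CHJK26} recently showed that the undirected graph has at most one infinite cluster, and deduced that its percolation function is continuous except possibly at the critical point. For the directed graph they obtained such results when $d=2$ and $p\ge1/2$. They left open whether either graph percolates at criticality.

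For Bernoulli percolation this question was answered in all dimensions only in 2026. Kozma and Nitzan~\cite{KN24} had reduced it to the inequality
\begin{equation}\label{eq:KN}
\P(o\leftrightarrow b)\ge\P(o\leftrightarrow M)\min_{a\in M}\P(a\leftrightarrow b)
\end{equation}
for independent percolation on finite undirected graphs. This was proved by AI systems~\cite{Led26,OAI26}, with expositions and shorter proofs in~\cite{BR26,Gou26,Jor26}. The inequality has since been extended to random-cluster measures with $q\ge1$~\cite{JLS26} and applied to long-range percolation~\cite{Pei26}. These models are all undirected and positively associated. Positive association is also assumed in the planar criterion of~\cite{Bal26}.

The $2dp$-neighbor graph presents two obstacles. First, arrows with a common tail are negatively correlated. As pointed out in~\cite{CHJK26}, this rules out the correlation inequalities behind~\eqref{eq:KN}. It also rules out the square-root trick, which is how renormalization arguments steer a cluster in a chosen direction. Second, the proofs of~\eqref{eq:KN} use that connected vertices have the same cluster, and for directed graphs the inequality fails even with independent edges (Section~\ref{sec:discussion}).

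\paragraph{Main results.}
Our first result answers the question of~\cite{CHJK26}: for every $d\ge2$, neither the directed nor the undirected $2dp$-neighbor graph percolates at its critical point. Both percolation functions are continuous on $[0,1]$. Moreover, infinite strongly connected clusters appear at the same threshold as infinite forward clusters (Theorem~\ref{thm:main}).

Our second result is the reason behind the first. For a large class of models in which vertices choose their out-neighbors independently, percolation is stable under small changes of the local law and already takes place in a slab (Theorem~\ref{thm:open}). No assumption is made on the sign of the correlations. The class contains the spatial SIR epidemic with a general infectious period, which therefore dies out at its critical infection rate (Corollary~\ref{cor:SIR}).

Our third result is the gluing theorem that takes the place of~\eqref{eq:KN} (Theorem~\ref{thm:glue}). It comes from a single estimate on cluster explorations, which also supplies a substitute for the square-root trick. We do not use~\eqref{eq:KN}, so the argument also gives a new proof for Bernoulli bond percolation.

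\paragraph{Outline.}
The models and theorems are presented in Section~\ref{sec:set}, together with the idea of the proof and what remains open. Sections~\ref{sec:prelim}--\ref{sec:explore} establish the exploration estimate. We apply it in Section~\ref{sec:glue}, carry out the renormalization in Section~\ref{sec:renorm}, and return to the $2dp$-neighbor graph in Section~\ref{sec:final}.

\section{Setting and main results}\label{sec:set}
\subsection{Setting}
Let $d\ge2$. We denote by $o$ the origin of $\Z^d$, by $\calN_x$ the set of nearest neighbors of $x$, and by $\Lambda_t$ the set of $x\in\Z^d$ with $\|x\|_\infty\le t$. Distances refer to $\|\cdot\|_\infty$, and a \emph{box} is a product of finite nonempty intervals of integers. An \emph{edge} of $\Z^d$ is an ordered pair of nearest neighbors.

\paragraph{Local laws.}
A \emph{local law} is a probability measure $\mu$ on the subsets of $\calN_o$. Under $\P_\mu$ the \emph{out-sets} $A_x\subset\calN_x$ are independent, and $A_x-x$ has law $\mu$. The law is \emph{exchangeable} if the mass of a set depends only on its size. We call it \emph{admissible} if it is exchangeable and gives positive mass both to sets of size one and to sets of size two. Let $\kappa(\mu)$ be the smallest positive mass that $\mu$ assigns to a single set.

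In the \emph{$2dp$-neighbor graph}, $p\in[0,1]$, the local law is the exchangeable law for which $|A_x|\in\{\lfloor2dp\rfloor,\lceil2dp\rceil\}$ has mean $2dp$. It is admissible exactly when $1<2dp<2$.

In the \emph{SIR epidemic} with rate $\beta>0$, the vertices carry i.i.d.\ infectious periods $\tau_x\in(0,\infty)$. Given $\tau_x$, each neighbor of $x$ belongs to $A_x$ independently with probability $1-e^{-\beta\tau_x}$. The vertices that are ever infected by an outbreak at $o$ are those that can be reached from $o$ along arrows~\cite{Kuu82}.

\paragraph{Clusters and percolation.}
In the directed case $*=\rD$, the site $x$ \emph{generates} the edges $(x,y)$ with $y\in A_x$. In the undirected case $*=\rU$, it generates these edges and their reversals. We write $\omega_W$ for the set of edges generated by the sites in $W\subset\Z^d$. For a set $G$ of edges, ``$S\rs T$ in $G$'' means that a directed path in $G$, possibly of length zero, leads from a vertex of $S$ to a vertex of $T$. The \emph{cluster of $S$ in $G$} is the set of vertices that can be reached from $S$ in this way. If $G$ is not specified, then $G=\omega_{\Z^d}$, and its edges are called \emph{open}.

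For $*\in\{\rD,\rU\}$, let $\theta^*(\mu)$ be the probability that the cluster of $o$ is infinite. Let $\theta^\rS(\mu)$ be the probability that the \emph{strong cluster} $\{x\colon o\rs x\text{ and }x\rs o\}$ of the directed graph is infinite. For the $2dp$-neighbor graph we write $\theta^*_d(p)$, and $p^*_{\rm c}(d):=\inf\{p\colon\theta^*_d(p)>0\}$.

\subsection{Results}
\begin{theorem}[No percolation at criticality]\label{thm:main}
Let $d\ge2$.
\begin{enumerate}[(i)]
\item For $*\in\{\rD,\rS,\rU\}$ we have $\theta^*_d(p^*_{\rm c}(d))=0$.
\item The functions $\theta^\rD_d$ and $\theta^\rU_d$ are continuous on $[0,1]$.
\item We have $p^\rS_{\rm c}(d)=p^\rD_{\rm c}(d)$.
\end{enumerate}
\end{theorem}

We deduce this from the fact that percolation is an open condition on the local law.

\begin{theorem}[Stability and slab percolation]\label{thm:open}
Let $d\ge2$ and $*\in\{\rD,\rU\}$, and let $\mu$ be admissible with $\theta^*(\mu)>0$. There is $L\in\N$ such that the following holds for every exchangeable $\nu$ that has the same support as $\mu$ and is sufficiently close to it. With positive $\P_\nu$-probability, the set $\N_0^2\times\{-L,\dots,L\}^{d-2}$ contains an infinite self-avoiding open path. In particular, $\theta^*(\nu)>0$.
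\end{theorem}

The local law of the epidemic has full support and depends continuously on $\beta\in(0,\infty)$. So the next statement follows at once.

\begin{corollary}[The critical epidemic dies out]\label{cor:SIR}
For every $d\ge2$ and every law of the infectious period on $(0,\infty)$, the set of rates $\beta$ at which the SIR epidemic survives with positive probability is open. Hence almost surely only finitely many vertices are infected at the critical rate.
\end{corollary}

The interest of the corollary lies in $d\ge3$, since in the plane the crossing methods of Cox and Durrett~\cite{CD88} are available. For rates strictly above the critical one, slab percolation was proved by Andjel, Chabot and Saada~\cite{ACS}.

The main step towards Theorem~\ref{thm:open} says that a cluster which is very likely to reach a box can be continued from there, without sprinkling.

\begin{theorem}[Gluing]\label{thm:glue}
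Fix $d\ge2$, $*\in\{\rD,\rU\}$ and $\kappa>0$. For every $\alpha\in(0,1)$ there is $\delta=\delta(\alpha)\in(0,\alpha)$, and for every $m\in\N$ there is $R=R(\alpha,m)\in\N$, with the following property. Let $\mu$ be admissible with $\kappa(\mu)\ge\kappa$. Let $B$ be a box, let $V$ and $W$ be finite sets with $B+\Lambda_R\subset V\subset W$, let $S$ be a finite set disjoint from $B+\Lambda_R$, and let $T\subset\Z^d$. Let $H$ be a finite deterministic set of edges whose endpoints are at distance at least $|V|^{1/(2d)}$ from $V$. If $\P_\mu(S\rs B\text{ in }\omega_W\cup H)\ge1-\delta$, then
\[
\P_\mu(S\rs T\text{ in }\omega_W\cup H)\ge\min_{x\in B+\Lambda_R}\P_\mu(x+\Lambda_m\rs T\text{ in }\omega_V)-\alpha\,.
\]
\end{theorem}

The set $H$ will stand for the edges revealed earlier in a renormalization. It is essential that $\delta$ does not depend on $m$.

\subsection{Discussion}\label{sec:discussion}
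\paragraph{Directed graphs.}
To see that~\eqref{eq:KN} fails for directed graphs, take $M=\{a_1,a_2\}$. Open the edges $(o,a_i)$ and $(a_i,b)$ independently with probability $1/2$, and the edges $(a_i,o)$ with probability one. The left-hand side of~\eqref{eq:KN} is then $7/16$, and the right-hand side is $\frac34\cdot\frac58=\frac{15}{32}$. Limits to generalizing the inequality are also discussed in~\cite[Section~5]{KN24}.

\paragraph{The idea of the proof.}
Suppose that a cluster is likely to contain many points of a set $M$, and that each $a\in M$ has a high probability $u_a$ of being connected to a target. Exploring the cluster turns the $u_a$ into martingales. The danger is that they drop at exactly those points which end up in the cluster.

We therefore follow a soft maximum of the $u_a$ over the points still within reach. Reach is measured by a set function $\varphi(T)$, roughly minus the logarithm of the probability of missing $T$. Since $-\log$ is convex, each step of the exploration raises the soft maximum on average, and the gain is quadratic in the amount by which the maximizing weights move. The loss due to correlations, whatever their sign, is only linear in that amount. Completing the square leaves a small multiple of the squared increments of the $u_a$, and these have a bounded sum.

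\paragraph{Borrowed ingredients.}
Lemma~\ref{lem:four} is a form of the inequalities of van den Berg, H\"aggstr\"om and Kahn~\cite{BK01,BHK06}. The soft maximum combines the Lov\'asz extension of a submodular function~\cite{Lov83} with the optimized certainty equivalent of~\cite{BT07}. The renormalization follows Grimmett and Marstrand~\cite{GM90}, and we take from~\cite{KN24} the device of revealing a corridor slice by slice so that errors do not accumulate. Lemma~\ref{lem:strict} adapts the projection argument of Liu, Xiang and Zou~\cite{LXZ26}.

\paragraph{What remains open.}
We do not treat the bidirectional graph, in which an edge must be chosen by both endpoints. Our proof uses that the graph formed by the compulsory arrows has small components, even conditionally on the exploration, and we can verify this only for one compulsory arrow per vertex. For $\theta^\rS_d$, Theorem~\ref{thm:main} gives continuity at the critical point but says nothing about continuity above it.

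\section{Proofs}
Until the end of Section~\ref{sec:renorm} we fix $*\in\{\rD,\rU\}$ and an admissible law $\mu$ with $\kappa(\mu)\ge\kappa$, and we write $\P=\P_\mu$. The constants $c,C\in(0,\infty)$ depend only on $d$ and $\kappa$ and may change from line to line.

\subsection{Preliminaries}\label{sec:prelim}
A set function $\varphi$ is \emph{submodular} if $\varphi(T\cup T')+\varphi(T\cap T')\le\varphi(T)+\varphi(T')$ for all $T,T'$. Our first lemma concerns independent edges. We will apply it after conditioning on part of the randomness.

\begin{lemma}\label{lem:four}
Open the edges of a finite directed graph independently, with arbitrary probabilities. Let $N(S,T)$ be the probability that no open path leads from $S$ to $T$. Then
\begin{equation}\label{eq:four}
N(S,T)\,N(S',T')\le N(S\cup S',T\cap T')\,N(S\cap S',T\cup T')\,.
\end{equation}
Thus, where it is finite, $\varphi(S,T):=-\log N(S,T)$ is submodular in each argument, and for $S'\subset S$ the difference $\varphi(S,T)-\varphi(S',T)$ is nondecreasing in $T$.
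\end{lemma}
\begin{proof}
We follow the method of~\cite{BK01} and use induction on the number of edges. Suppose that some edge $e$ starts in $S\cap S'$. Let $f_1(i),\dots,f_4(i)$ be the four probabilities in~\eqref{eq:four}, conditioned on the state $i\in\{0,1\}$ of $e$. They can be computed in the graph without $e$, by adding the head of $e$ to the source if $i=1$. The induction hypothesis and monotonicity give $f_1(i)f_2(j)\le f_3(i\vee j)f_4(i\wedge j)$. Then~\eqref{eq:four} follows from the four functions theorem~\cite{AD78} on $\{0,1\}$. An edge ending in $T\cap T'$ is treated symmetrically. If there is no edge of either kind, then the left-hand side vanishes or the right-hand side equals one. The last assertions are the cases $S=S'$, $T=T'$, and $S'\subset S$, $T'\subset T$.
\end{proof}

The next lemma serves in place of deletion tolerance.

\begin{lemma}\label{lem:block}
Let $W,W'\subset\Z^d$ be disjoint with $W$ finite, let $S$ be a finite set disjoint from $W'$, and let $H$ be a finite set of edges. Let $\calC$ be the cluster of $S$ in $\omega_W\cup H$. Let $Y:=W'\cap\calC$ if $*=\rD$, and let $Y$ be the set of sites of $W'$ in or adjacent to $\calC$ if $*=\rU$. Given $(A_x)_{x\in W}$, with probability at least $\kappa^{|Y|}$, every vertex of the cluster of $S$ in $\omega_{W\cup W'}\cup H$ lies in $\calC$ or has all its neighbors in $\calC$.
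\end{lemma}
\begin{proof}
We prescribe an out-set of size one for each $y\in Y$. If $y\in\calC$, then $y$ has a neighbor in $\calC$, because $y\notin S$, and we let it choose that neighbor. This settles the directed case. In the undirected case, let $y\in Y\setminus\calC$ choose a neighbor outside $\calC$ if it has one, and any neighbor otherwise. Let $Y'$ be the set of sites of the latter kind. An edge leaving $\calC\cup Y'$ would have to start in $\calC$ and be generated by a site of $Y$. Our choices exclude this.
\end{proof}

\subsection{The potential}\label{sec:potential}
This section is deterministic. Fix a finite nonempty set $M$ and $\eps\in(0,1/16]$. Given $u\in[0,1]^M$, list $M$ as $a_1,a_2,\dots$ so that $u_{a_1}\ge u_{a_2}\ge\cdots$. For a real function $\varphi$ on the subsets of $M$ with $\varphi(\emptyset)=0$, put $\rho_{a_i}(\varphi):=\varphi(\{a_1,\dots,a_i\})-\varphi(\{a_1,\dots,a_{i-1}\})$. For $k\in\{1,2,3\}$ and $\lambda\in\mathbb R$ let
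\begin{equation}\label{eq:I}
I_k(\varphi,\lambda):=\eps\sum_{a\in M}\rho_a(\varphi)(u_a-\lambda)_+^k=\eps\int_0^\infty ks^{k-1}\varphi(\{a\colon u_a>\lambda+s\})\,ds\,.
\end{equation}
This is linear in $\varphi$. If $\varphi\ge0$, it is nonnegative and nonincreasing in $\lambda$, as the substitution $t=\lambda+s$ shows. We call $\varphi$ a \emph{capacity} if it is nondecreasing. In that case we define
\[
\Theta(\varphi,\lambda):=\lambda+\tfrac13\big(\lambda_-^3+I_3(\varphi,\lambda)\big)\,,\qquad\Psi(\varphi,u):=\min_{\lambda\in\mathbb R}\Theta(\varphi,\lambda)\,,
\]
where $\lambda_-:=\max\{-\lambda,0\}$. The function $\Theta(\varphi,\cdot)$ is convex and twice continuously differentiable, and its derivative vanishes when
\begin{equation}\label{eq:foc}
\lambda_-^2+I_2(\varphi,\lambda)=1\,.
\end{equation}
This equation has a solution, and every solution lies in $[-1,1)$. There $\lambda_-$ and all $(u_a-\lambda)_+$ are at most $2$, so
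\begin{equation}\label{eq:second}
\partial_\lambda^2\Theta=2(\lambda_-+I_1)\ge\lambda_-^2+I_2=1\,.
\end{equation}
Hence the minimizer $\lambda(\varphi)$ is unique, and by~\eqref{eq:foc} it is nondecreasing in $\varphi$. The \emph{weights} of $\varphi$ at $u$ are
\[
\pi_a(\varphi):=\eps\rho_a(\varphi)\big(u_a-\lambda(\varphi)\big)_+^2\,,\qquad a\in M\,.
\]

\begin{lemma}\label{lem:potential}
Let $u\in[0,1]^M$, and let $\varphi,\varphi^+,\varphi_0,\varphi_1$ be capacities. Write $J(\psi):=I_2(\psi,\lambda(\varphi^+))$.
\begin{enumerate}[(i)]
\item $\Psi(\varphi,u)$ is nondecreasing in $u$, and $\Psi(\varphi,u)\ge\max\{-1,\ \min_au_a-(\eps\varphi(M))^{-1/2}\}$.
\item If $\varphi$ is submodular, then $\Psi(\varphi,u')\ge\Psi(\varphi,u)+\langle\pi(\varphi),u'-u\rangle$ for all $u'\in[0,1]^M$.
\item If $\varphi^+-\varphi$ is nondecreasing, then $\|\pi(\varphi^+)-\pi(\varphi)\|_1\le2J(\varphi^+-\varphi)$.
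\item Suppose that $\varphi_0\le\varphi_1\le\varphi^+$ and $\varphi_1-\varphi_0\le Z$ for a number $Z$. For $q\in[0,1]$ let $\varphi_q:=-\log((1-q)e^{-\varphi_0}+qe^{-\varphi_1})$. Then
\[
(1-q)\Psi(\varphi_0,u)+q\Psi(\varphi_1,u)-\Psi(\varphi_q,u)\ge\frac{q(1-q)}{32\,\eps\,(1+Z)^2}\,J(\varphi_1-\varphi_0)^2\,.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Monotonicity is clear from the integral in~\eqref{eq:I}. Moreover $\Psi\ge\lambda(\varphi)\ge-1$, and~\eqref{eq:foc} gives $\eps\varphi(M)(\min_au_a-\lambda(\varphi))_+^2\le1$.

(ii) Keep the increments $\rho_a=\rho_a(\varphi)$ that belong to the ordering of $u$. For $a_i\in T$, submodularity bounds $\rho_{a_i}$ by $\varphi(T\cap\{a_1,\dots,a_i\})-\varphi(T\cap\{a_1,\dots,a_{i-1}\})$. Hence $\varphi(T)\ge\sum_{a\in T}\rho_a$ for all $T$. Inserting this in the integral in~\eqref{eq:I} for $u'$, we find
\[
\Psi(\varphi,u')\ge\min_{\lambda'}\Big[\lambda'+\tfrac13(\lambda')_-^3+\tfrac\eps3\sum_a\rho_a(u'_a-\lambda')_+^3\Big]\,.
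\]
The bracket is jointly convex in $(u',\lambda')$. At $(u,\lambda(\varphi))$ it has value $\Psi(\varphi,u)$ and gradient $(\pi(\varphi),0)$. This proves~(ii).

(iii) Here $\rho(\varphi)\le\rho(\varphi^+)$ and $\lambda(\varphi)\le\lambda(\varphi^+)$. So the vector $\tilde\pi_a:=\eps\rho_a(\varphi)(u_a-\lambda(\varphi^+))_+^2$ lies below both $\pi(\varphi)$ and $\pi(\varphi^+)$, and $\|\pi(\varphi^+)-\tilde\pi\|_1=J(\varphi^+-\varphi)$. By~\eqref{eq:foc}, $\|\pi(\varphi)\|_1=1-\lambda(\varphi)_-^2\le\|\pi(\varphi^+)\|_1$. Therefore also $\|\pi(\varphi)-\tilde\pi\|_1\le J(\varphi^+-\varphi)$.

(iv) Each $\varphi_q$ is a capacity below $\varphi^+$. Let $\eta:=\partial_q\varphi_q$. Direct differentiation gives
\[
\partial_q^2\varphi_q=\eta^2\qquad\text{and}\qquad\eta\ge1-e^{-(\varphi_1-\varphi_0)}\ge\frac{\varphi_1-\varphi_0}{1+Z}\,.
\]
Put $\lambda:=\lambda(\varphi_q)\le\lambda(\varphi^+)$ and $v:=I_2(\eta,\lambda)$, so that $v\ge J(\varphi_1-\varphi_0)/(1+Z)$. The function $\Theta(\varphi_q,\lambda)$ has partial derivatives $\partial_q^2\Theta=I_3(\eta^2,\lambda)/3$ and $\partial_q\partial_\lambda\Theta=-v$. Since $\lambda\ge-1$, the integrand in~\eqref{eq:I} vanishes for $s>2$. The Cauchy--Schwarz inequality on $[0,2]$ thus yields $v^2\le8\eps\,\partial_q^2\Theta$. By the implicit function theorem and~\eqref{eq:second},
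\[
\frac{d^2}{dq^2}\Psi(\varphi_q,u)=\partial_q^2\Theta-\frac{(\partial_q\partial_\lambda\Theta)^2}{\partial_\lambda^2\Theta}\ge\frac{v^2}{8\eps}-v^2\ge\frac{J(\varphi_1-\varphi_0)^2}{16\,\eps\,(1+Z)^2}\,.
\]
This holds for all $q\in[0,1]$, and integrating twice proves~(iv).
\end{proof}

\subsection{The exploration estimate}\label{sec:explore}
\paragraph{The exploration.}
Let $S,W\subset\Z^d$ be finite, and let $H$ be a finite set of edges. We explore the cluster of $S$ in $\omega_W\cup H$. At time $t$ we have a set $S_t$ of reached vertices, and some sites of $W$ are \emph{revealed}. Each unrevealed $x\in W$ has a set $R_x\subset\calN_x$ that is known to contain $A_x$. Initially $S_0$ is the cluster of $S$ in $H$, no site is revealed, and $R_x=\calN_x$.

An unrevealed site $x\in W$ is \emph{available} if $x\in S_t$, or if $*=\rU$ and $R_x\cap S_t\ne\emptyset$. At time $t$ we \emph{query} the first available site $x$ in a fixed order. Call a set $E\subset R_x$ \emph{attached} if $x\in S_t$ or $E\cap S_t\ne\emptyset$.
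\begin{itemize}
\item If $A_x$ is attached, then the \emph{outcome} of the query is the set $A_x$. The site $x$ becomes revealed, and $S_{t+1}$ is the cluster of $S_t\cup\{x\}\cup A_x$ in $H$.
\item Otherwise the outcome is a \emph{miss}. We replace $R_x$ by $R_x\setminus S_t$ and set $S_{t+1}:=S_t$.
\end{itemize}
Misses occur only in the undirected case. The process stops at a bounded time $\tau$, when no site is available. Then $S_\tau$ is the cluster of $S$ in $\omega_W\cup H$.

Let $\F_t$ be generated by the first $t$ outcomes. Given $\F_t$, the out-sets remain independent. That of an unrevealed site $x\in W$ is conditioned only on $A_x\subset R_x$, and those outside $W$ are unconditioned. Every possible outcome has conditional probability at least $\kappa$. Note also that $\calN_x\setminus R_x\subset S_t$, and that revealed sites and their out-sets lie in $S_t$. When $x$ is queried at time $t$, we write
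\[
S_t^+:=S_t\cup\{x\}\cup R_x\,.
\]
The edges generated by $x$ have both endpoints in $S_t^+$, so they do not affect connections from $S_t^+$.

\begin{proposition}\label{prop:select}
Let $\eps\in(0,1/16]$ and $h\in(0,1]$. Let $M\subset\Z^d$ be finite and $X:=M\cap S_\tau$, and assume that
\begin{equation}\label{eq:many}
\E\big[e^{-h|X|}\big]\le\eps\exp(-\eps^{-3})\,.
\end{equation}
Let $u(t),\tilde u(t)\in[0,1]^M$ and $D_t\ge0$ be $\F_t$-measurable and satisfy, on $\{t<\tau\}$,
\[
\E[\tilde u(t+1)\mid\F_t]=u(t)\,,\qquad\|\tilde u(t+1)-u(t)\|_\infty\le D_t\,,\qquad u(t+1)\ge\tilde u(t+1)\,.
\]
Assume that $D_t=0$ whenever the site queried at time $t$ is at distance less than $|M|^{1/(2d)}$ from an endpoint of an edge of $H$. Then, for every random variable $\lambda\ge0$,
\[
\min_{a\in M}u_a(0)\le\E\Big[\lambda+h\sum_{a\in X}(u_a(\tau)-\lambda)_+^3\Big]+C\eps\Big(1+\E\sum_{t<\tau}D_t^2\Big)\,.
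\]
\end{proposition}

In words, the values $u_a$ cannot drop by much at all the points of $M$ that the cluster finds.

\begin{proof}
\emph{Step 1: A random environment.} Let $k_0\in\{0,1\}$ be the smallest possible size of an out-set, and let $q:=\P(|A_o|>k_0)\in[\kappa,1-\kappa]$. Independently for each $x\in W$, sample $A_x^1$ with the law of $A_x$ given $|A_x|>k_0$, and let $A_x^0$ be a uniform subset of $A_x^1$ of size $k_0$. With an independent Bernoulli variable $b_x$ of parameter $q$, we realize the out-set as $A_x=A_x^{b_x}$. Write $\xi_x:=(A_x^0,A_x^1)$ and $\xi:=(\xi_x)_{x\in W}$. Define the capacities
\[
\varphi_t(T):=-\log\E\big[e^{-h|S_\tau\cap T|}\bigm|\F_t,\xi\big]\in[0,|M|]\,,\qquad T\subset M\,.
\]

Given $\F_t$ and $\xi$, the bits of the unrevealed sites are independent. The bit $b_x$ has parameter $q$ if $A_x^1\subset R_x$ and is zero otherwise. We encode this in an auxiliary directed graph with independent edges. The edges of $H$, and those that the unrevealed sites generate from their sets $A^0_x$, are open with probability one. Each undetermined bit $b_x$ is the state of an edge $(x',x'')$ between two new vertices. There are surely open edges from $x''$ to all of $\{x\}\cup A^1_x$, and from $x$ to $x'$. If $*=\rU$, there are also surely open edges from all of $A_x^1$ to $x'$. Finally, each $a\in M$ has an edge to a new vertex $\hat a$, open with probability $1-e^{-h}$. Then
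\[
e^{-\varphi_t(T)}=N(S_t,\{\hat a\colon a\in T\})
\]
in the notation of Lemma~\ref{lem:four}. In particular, $\varphi_t$ is submodular.

Let $\Psi_t:=\Psi(\varphi_t,u(t))$. Note that $\varphi_t$ depends on the environment $\xi$, whereas $u(t)$ does not. We will show that, on $\{t<\tau\}$,
\begin{equation}\label{eq:drift}
\E[\Psi_{t+1}-\Psi_t\mid\F_t]\ge-C\eps D_t^2\,.
\end{equation}
This implies the proposition. Indeed, \eqref{eq:many} and Markov's inequality give $\P(\varphi_0(M)<\eps^{-3})\le\eps$. So $\E\Psi_0\ge\min_au_a(0)-3\eps$ by Lemma~\ref{lem:potential}(i). At the other end, $\varphi_\tau(T)=h|X\cap T|$, and hence $\Psi_\tau\le\lambda+h\sum_{a\in X}(u_a(\tau)-\lambda)_+^3$ for every $\lambda\ge0$.

\emph{Step 2: Comparing the outcomes of a query.} Let $x$ be queried at time $t$, and let $\mathcal G$ be generated by $\F_t$ and $(\xi_w)_{w\ne x}$. In the auxiliary graph, replace the part that belongs to $x$ by the edges generated from a fixed out-set $E\subset R_x$, and call the resulting capacity $\varphi^E$. Let $\Phi(Y)$ be the capacity obtained by deleting this part and using the source $S_t\cup Y$. Put $\varphi^+:=\Phi(S_t^+)$. These capacities are $\mathcal G$-measurable. They satisfy $\varphi^\emptyset=\Phi(\emptyset)\le\varphi^E\le\varphi^+$, and $\varphi^E=\Phi(\{x\}\cup E)$ if $E$ is attached.

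Call a possible value $(E,E')$ of $\xi_x$ \emph{useful} if $E'\subset R_x$ and $E'$ is attached. Given $\mathcal G$, each useful pair has probability at least $\kappa/(2d)$. If $\xi_x=(E,E')$ is useful, then $e^{-\varphi_t}=(1-q)e^{-\varphi^E}+qe^{-\varphi^{E'}}$, and the outcome determines $b_x$. So $\varphi_{t+1}$ equals $\varphi^E$ or $\varphi^{E'}$, with probabilities $1-q$ and $q$. If $\xi_x$ is not useful, then it determines the outcome, and $\varphi_{t+1}=\varphi_t$.

In all cases $\varphi^+$ arises from $\varphi_{t+1}$ by enlarging the source to $S_t^+$. By Lemma~\ref{lem:four}, $\varphi^+-\varphi_{t+1}$ is therefore nondecreasing. We claim that
\begin{equation}\label{eq:useful}
\varphi^+-\varphi_{t+1}\le\varphi^+-\varphi^{A_x^0}\le\sum_{(E,E')\text{ useful}}\big(\varphi^{E'}-\varphi^E\big)\,.
\end{equation}
The first inequality is monotonicity. If $R_x=\emptyset$, then $x\in S_t$ and the second is trivial. Otherwise choose $y\in R_x$ such that $\{y\}$ is attached, and recall that $\Phi(Y)$ is nondecreasing and submodular in $Y$. For $k_0=0$ this gives
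\[
\varphi^+-\varphi^\emptyset\le\sum_{z\in R_x}\big(\varphi^{\{y,z\}}-\varphi^\emptyset\big)\,.
\]
For $k_0=1$ it gives
\[
\varphi^+-\varphi^{\{y\}}\le\sum_{z\in R_x\setminus\{y\}}\big(\varphi^{\{y,z\}}-\varphi^{\{y\}}\big)\,,
\]
and if $A_x^0=\{z\}\ne\{y\}$ we add the inequality $\varphi^{\{y\}}-\varphi^{\{z\}}\le\varphi^{\{y,z\}}-\varphi^{\{z\}}$. The pairs that appear are distinct, and they are useful because $\mu$ is admissible. This proves~\eqref{eq:useful}.

\emph{Step 3: Gain and loss.} Take the weights $\pi$ and the functional $J$ of Lemma~\ref{lem:potential} at $u=u(t)$. Define the $\mathcal G$-measurable quantities
\[
\sigma:=\sum_{(E,E')\text{ useful}}J\big(\varphi^{E'}-\varphi^E\big)\qquad\text{and}\qquad Z:=\max_{T\subset M}\big(\varphi^+(T)-\varphi^\emptyset(T)\big)\,.
\]
By Lemma~\ref{lem:potential}(i) and~(ii),
\[
\Psi_{t+1}-\Psi_t\ge\big[\Psi(\varphi_{t+1},u)-\Psi(\varphi_t,u)\big]+\big\langle\pi(\varphi_{t+1}),\tilde u(t+1)-u\big\rangle\,.
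\]
We take expectations given $\mathcal G$. The number of useful pairs is bounded, so by Step~2 and Lemma~\ref{lem:potential}(iv) the first term contributes at least $c\sigma^2/(\eps(1+Z)^2)$.

Given $\F_t$, the outcome is independent of $(\xi_w)_{w\ne x}$. Hence $\E[\tilde u(t+1)-u\mid\mathcal G]=0$, and in the second term we may replace $\pi(\varphi_{t+1})$ by $\pi(\varphi_{t+1})-\pi(\varphi^+)$. By Lemma~\ref{lem:potential}(iii) and~\eqref{eq:useful}, this vector has $\ell^1$-norm at most $2\sigma$. Altogether,
\begin{equation}\label{eq:square}
\E[\Psi_{t+1}-\Psi_t\mid\mathcal G]\ge\frac{c\,\sigma^2}{\eps(1+Z)^2}-2D_t\sigma\ge-C\eps D_t^2(1+Z)^2\,.
\end{equation}

\emph{Step 4: The size of $Z$.} It remains to show that $\E[Z^2\mid\F_t]\le C$ when $D_t\ne0$. Let $\mathcal K$ be the set of vertices that can be reached from $S_t^+\setminus S_t$, without entering $S_t$, along the edges generated from the sets $A^0_w$ with $w\in W\setminus(S_t\cup\{x\})$.

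Suppose that $\mathcal K$ contains no endpoint of an edge of $H$. Consider the event that $b_w=0$ for all unrevealed $w\ne x$ in or adjacent to $\mathcal K$, and that the edges $(a,\hat a)$ with $a\in\mathcal K\cap M$ are closed. It is decreasing and has probability at least $e^{-C|\mathcal K|}$. On this event, no vertex $\hat a$ can be reached from $S_t^+$ while avoiding $S_t$. The Harris inequality in the auxiliary graph thus gives $Z\le C|\mathcal K|$. In any case $Z\le|M|$.

If $k_0=0$, then $\mathcal K\subset\{x\}\cup\calN_x$. Let $k_0=1$. The \emph{orbit} of $v\notin S_t$ is obtained by moving from each vertex $w$ to the element of $A_w^0$, for as long as $w\in W\setminus\{x\}$ and that element is not in $S_t$. Given $\F_t$, the sets $A_w^0$ with $w\in W\setminus S_t$ are independent uniform singletons in $R_w\supset\calN_w\setminus S_t$. So whenever an orbit moves to a new vertex, it next stops or steps back with probability at least $1/(2d)$. The number of vertices of an orbit therefore has an exponential tail.

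If $v\in\mathcal K$, then the orbit of $v$ meets the orbit of a vertex of $S_t^+\setminus S_t$. This holds also for $*=\rU$, since the orbits of the two endpoints of an edge merge. Consequently, for either value of $k_0$,
\[
\P(v\in\mathcal K\mid\F_t)\le Ce^{-c\|v-x\|_\infty}\qquad\text{for all }v\in\Z^d\,.
\]
Minkowski's inequality gives $\E[|\mathcal K|^2\mid\F_t]\le C$. When $D_t\ne0$, the conditional probability that $\mathcal K$ contains an endpoint of an edge of $H$ is at most $C\exp(-c|M|^{1/(2d)})\le C|M|^{-2}$. Hence $\E[Z^2\mid\F_t]\le C$, and~\eqref{eq:drift} follows from~\eqref{eq:square}.
\end{proof}

\subsection{Steering and gluing}\label{sec:glue}
We apply Proposition~\ref{prop:select} twice. The first application replaces the square-root trick. A \emph{face} of $\Lambda_n$ is an image of $\{n\}\times\{0,\dots,n\}^{d-1}$ under a permutation of the coordinates and sign changes. There are $d2^d$ faces.

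\begin{lemma}\label{lem:face}
Assume that $\theta^*(\mu)>0$. For every $\alpha>0$ there is $m\in\N$ such that, for all $n\ge m+2$ and every face $F$ of $\Lambda_n$,
\[
\P(\Lambda_m\rs F+\Lambda_1\text{ in }\omega_{\Lambda_n})\ge1-\alpha\,.
\]
\end{lemma}
\begin{proof}
Explore with $S=\Lambda_m$, $W=\Lambda_{n-1}$ and $H=\emptyset$, and take $M:=\Lambda_n\setminus\Lambda_{n-2}$ and $h:=1$. In Lemma~\ref{lem:block} with $W'=\Z^d\setminus W$ we have $|Y|\le(2d+1)|X|$. Therefore, for every $k\in\N$,
\[
\E\big[e^{-|X|}\big]\le e^{-k}+\kappa^{-(2d+1)k}\,\P(\text{the cluster of }\Lambda_m\text{ is finite})\,.
\]
By ergodicity, the last probability tends to zero as $m\to\infty$. So for any given $\eps$, condition~\eqref{eq:many} holds for large $m$, uniformly in $n$.

For each $a\in M$ choose a face $F_a$ with $a\in F_a+\Lambda_1$. Let $u_a(t)=\tilde u_a(t)$ be the conditional probability, given $\F_t$, that $S_\tau$ does \emph{not} meet $F_a+\Lambda_1$. These are at most $d2^d$ different martingales with values in $[0,1]$. Let $D_t$ be the largest absolute increment of any of them over all possible outcomes at time $t$. Then $\kappa D_t^2$ is at most the sum of the conditional variances of their increments, so $\E\sum_tD_t^2\le C$. Moreover $u_a(\tau)=0$ for $a\in X$. Proposition~\ref{prop:select} with $\lambda=0$ gives $\min_au_a(0)\le C\eps$. By symmetry, the probability of missing $F+\Lambda_1$ is the same for all faces.
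\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
Let $\eps\in(0,1/16]$ be a small multiple of $\alpha$, to be fixed at the end, and put $\delta:=\eps\exp(-\eps^{-3})/3$. Let $C_m\ge1$ be the constant in~\eqref{eq:bessel} below, which depends only on $d$, $\kappa$ and $m$. Put $h:=\eps/C_m$, and choose $k$ with $e^{-hk}\le\delta$.

\emph{Step 1: A shell with many hits.} For $m\le j<R$ let $B^j:=B+\Lambda_j$, and let $\calC_j$ be the cluster of $S$ in $\omega_{W\setminus B^j}\cup H$. If $*=\rD$, let $M_j$ be the set of vertices of $B^j$ with a neighbor outside $B^j$. If $*=\rU$, let $M_j$ be the set of vertices outside $B^j$ with a neighbor in $B^j$. Put $X_j:=M_j\cap\calC_j$. Stopping a path at its first entrance into $B^j$, we see that $S\rs B$ in $\omega_W\cup H$ implies $X_j\ne\emptyset$. Hence $\P(X_j=\emptyset)\le\delta$.

We apply Lemma~\ref{lem:block} to the sets $W\setminus B^j$ and $B^j$. Here $|Y|\le(2d+1)^2|X_j|$. The set $B^{j-1}$ is disjoint from $\calC_j$, and for $j\ge2$ each of its vertices has a neighbor in $B^{j-1}$. So for $j\ge2$, given $1\le|X_j|\le k$, the cluster of $S$ in $\omega_W\cup H$ has distance $j$ or $j+1$ from $B$ with probability at least $\kappa^{(2d+1)^2k}$. It follows that
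\[
\sum_{m<j<R}\P(1\le|X_j|\le k)\le2\kappa^{-(2d+1)^2k}\,.
\]
If $R$ is large in terms of $m$, $k$ and $\delta$, some term of this sum is at most $\delta$. Fix such a $j$. We explore the cluster of $S$ in $\omega_{W\setminus B^j}\cup H$, with $M:=M_j$. Then $X=X_j$ and $\E[e^{-h|X|}]\le3\delta$, which is~\eqref{eq:many}.

\emph{Step 2: One process controls all increments.} For $a\in M$ choose a translate $Q_a\subset B^j$ of $\Lambda_m$ that contains $a$ if $*=\rD$, and a neighbor of $a$ if $*=\rU$. In Steps~2 and~3, all connections are in $\omega_V$. Define
\[
u_a(t):=\P(S_t\cup Q_a\rs T\mid\F_t)\qquad\text{and}\qquad g(t):=\P(S_t\rs T\mid\F_t)\,.
\]
Let $\tilde u_a(t+1)$ and $\tilde g(t+1)$ be the conditional probabilities of the same two events given $\F_{t+1}$. Since $S_t\subset S_{t+1}$, we have $u(t+1)\ge\tilde u(t+1)$ and $g(t+1)\ge\tilde g(t+1)$.

Let $x$ be queried at time $t$. If $x\notin V$, then $\tilde u(t+1)=u(t)$ and we take $D_t:=0$. As $M\subset V$, this meets the requirement on $H$ in Proposition~\ref{prop:select}.

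Now let $x\in V$. Define $u_a^+$ and $g^+$ like $u_a(t)$ and $g(t)$, with $S_t^+$ in place of $S_t$. These two probabilities do not change if we also condition on the outcome. If $T$ is reached from $S_t^+\cup Q_a$ but not from $S_t\cup Q_a$, then it is reached from $S_t^+$ but not from $S_t$. Hence, for all $a\in M$,
\[
0\le u_a^+-\tilde u_a(t+1)\le g^+-\tilde g(t+1)\,.
\]
Let $D_t$ be the maximum of the right-hand side over all possible outcomes. Both $\tilde u_a(t+1)$ and its conditional mean $u_a(t)$ lie in $[u_a^+-D_t,u_a^+]$, so they differ by at most $D_t$.

If $R_x=\emptyset$, then $S_t^+=S_t$ and $D_t=0$. Otherwise choose $y\in R_x$ with $\{y\}$ attached. Write $g^E$ for the value of $\tilde g(t+1)$ on the outcome $E$, and let $\Delta$ be the difference between the largest and smallest possible values of $\tilde g(t+1)$. A union bound gives
\[
g^+-g^{\{y\}}\le\sum_{z\in R_x\setminus\{y\}}\big(g^{\{y,z\}}-g^{\{y\}}\big)\le2d\Delta\,.
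\]
Thus $D_t\le(2d+1)\Delta$. Since each possible outcome has probability at least $\kappa$,
\[
\E[g(t+1)^2\mid\F_t]\ge g(t)^2+\Var(\tilde g(t+1)\mid\F_t)\ge g(t)^2+cD_t^2\,.
\]
This also holds when $D_t=0$. As $0\le g\le1$, we conclude that $\E\sum_{t<\tau}D_t^2\le C$.

\emph{Step 3: The terminal values.} We claim that
\begin{equation}\label{eq:bessel}
\sum_{a\in X}\big(u_a(\tau)-g(\tau)\big)^2\le C_m\,.
\end{equation}
We work conditionally on $\F_\tau$. The out-sets in $B^j$ then still have their original law. Let $\mathcal E:=\{S_\tau\rs T\}$ and $a\in X$. For a possible configuration $\zeta$ of the out-sets in $Q_a$, let $f_a(\zeta)$ be the probability of $\mathcal E$ given $\zeta$.

The difference $u_a(\tau)-g(\tau)$ is the probability that $Q_a\rs T$ while $\mathcal E$ fails. On this event, take a self-avoiding path $\gamma$ in $\omega_V$ from $Q_a$ to $T$. It avoids $a$, since $a\in S_\tau$. Take a self-avoiding lattice path $\gamma'$ from $a$ through $Q_a$, stopped at its first vertex on $\gamma$, and continue along $\gamma$. Give each vertex of $\gamma'\cap Q_a$ an out-set of size two that contains its neighbors on the combined path. Then $\mathcal E$ occurs.

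Any two sets in the support of $\mu$ are joined by a sequence of sets in the support in which consecutive sets are comparable by inclusion: pass through singletons and pairs. So we can move from the original configuration on $Q_a$ to the new one by such steps, and one of them changes whether $\mathcal E$ occurs. Since $\mathcal E$ is increasing, there are possible configurations $\zeta\le\zeta'$ on $Q_a$ such that, with the given out-sets outside $Q_a$, the event $\mathcal E$ occurs for $\zeta'$ but not for $\zeta$. For a fixed pair this has probability $f_a(\zeta')-f_a(\zeta)$. Hence
\[
u_a(\tau)-g(\tau)\le\sum_{\zeta\le\zeta'}\big(f_a(\zeta')-f_a(\zeta)\big)\le C'_m\sqrt{\Var f_a}\,,
\]
where $C'_m$ depends only on $d$, $\kappa$ and $m$.

Split $X$ into its residue classes modulo $(4m+3)\Z^d$. Within a class the boxes $Q_a$ are disjoint. The centered variables $f_a-\E f_a$ are then the projections of $\mathbf 1_{\mathcal E}$ onto mutually orthogonal subspaces, so their variances sum to at most one. This proves~\eqref{eq:bessel}.

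\emph{Step 4: Conclusion.} Proposition~\ref{prop:select} with $\lambda=g(\tau)$ yields
\[
\min_{a\in M}\P(Q_a\rs T\text{ in }\omega_V)\le\E[g(\tau)]+hC_m+C\eps\le\P(S\rs T\text{ in }\omega_W\cup H)+(C+1)\eps\,.
\]
The constant $C$ does not depend on $m$, and we choose $\eps\le\alpha/(C+1)$.
\end{proof}

\subsection{Renormalization}\label{sec:renorm}
In this section $\theta^*(\mu)>0$. We first steer the cluster of a fixed box through long thin corridors. Let $[x,y]$ denote the smallest box containing $x$ and $y$.

\begin{lemma}\label{lem:corridor}
For all $\alpha,\eta\in(0,1)$ there is $m\in\N$ such that, for all large $r$ and all $z\in\Lambda_{4r}$,
\[
\P\big(\Lambda_m\rs z+\Lambda_{\eta r}\text{ in }\omega_{[o,z]+\Lambda_{\eta r}}\big)\ge1-\alpha\,.
\]
\end{lemma}
\begin{proof}
Let $\ell_0:=\lceil32d/\eta\rceil$. Set $\alpha_{\ell_0}:=\alpha$ and $\alpha_k:=\delta(\alpha_{k+1}/2)$ for $0\le k<\ell_0$. Take $m$ from Lemma~\ref{lem:face} with error $\alpha_0/2$, and let $R:=\max_kR(\alpha_{k+1}/2,m)$. Let $n:=\lfloor\eta r/4\rfloor$, where $r$ is so large that $n\ge(\ell_0+1)(R+m+1)$.

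Choose points $o=z_0,\dots,z_\ell$ in $[o,z]$, with $\ell\le\ell_0$, with increments of the form $\pm ne_i$, and with $\|z_\ell-z\|_\infty<n$. Put
\[
B_k:=z_k+\Lambda_{n+k(R+m+1)}\qquad\text{and}\qquad V:=[o,z]+\Lambda_{3n}\,.
\]
For $k<\ell$ and $x\in B_k+\Lambda_{R+m}$ we have $x+\Lambda_n\subset V$. There is also a face $F$ of $\Lambda_n$ with $x+F+\Lambda_1\subset B_{k+1}$. Indeed, take the face in the direction $z_{k+1}-z_k$ whose other coordinates have signs opposite to those of $x-z_k$. Thus
\begin{equation}\label{eq:step}
\P(x+\Lambda_m\rs B_{k+1}\text{ in }\omega_V)\ge1-\alpha_0/2\qquad\text{for all }x\in B_k+\Lambda_{R+m}\,.
\end{equation}

We show by induction that $\P(\Lambda_m\rs B_k\text{ in }\omega_V)\ge1-\alpha_k$. This is trivial for $k=0$. If $o\in B_k+\Lambda_{R+m}$, the bound for $k+1$ is contained in~\eqref{eq:step}. Otherwise $\Lambda_m$ is disjoint from $B_k+\Lambda_R$, and the bound follows from~\eqref{eq:step} and Theorem~\ref{thm:glue} with $W=V$ and $H=\emptyset$. Finally, $B_\ell\subset z+\Lambda_{3n}$.
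\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
\emph{Step 1: A finite-size condition.} Fix $\alpha>0$ so small that oriented site percolation on $\N_0^2$ with parameter $1-6\alpha$ connects the origin to $(k,k)$ with probability at least $2/3$, for every $k$. This is possible by the usual contour argument, see~\cite{Dur84}.

We use Theorem~\ref{thm:glue} with $\kappa:=\kappa(\mu)/2$. Let $\delta_1:=\delta(\alpha)$ and $\delta_2:=\delta(\delta_1/2)$, and choose $K$ with $(1-\delta_2)^K\le\alpha$. Next take $m$ from Lemma~\ref{lem:corridor}, with error $\delta_1/4$ and $\eta=1/(32K)$. This order of choices is possible because $\delta$ does not depend on $m$. Let $R:=\max\{R(\alpha,m),R(\delta_1/2,m)\}$. Finally, let $s$ be a multiple of four and $r:=8Ks$, with $s$ so large that Lemma~\ref{lem:corridor} applies and $R+m+2\sqrt r\le s/4$.

If $\nu$ has the same support as $\mu$ and is close enough to it, then $\kappa(\nu)\ge\kappa$ and
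\begin{equation}\label{eq:finite}
\P_\nu\big(x+\Lambda_m\rs y+\Lambda_{s/4}\text{ in }\omega_{[x,y]+\Lambda_{s/4}}\big)\ge1-\delta_1/2\qquad\text{whenever }y-x\in\Lambda_{4r}\,.
\end{equation}
Indeed, up to translations these are finitely many events, each depending on finitely many sites. From now on we work under $\P_\nu$.

\emph{Step 2: Active nodes.} Identify $\Z^2$ with $\Z^2\times\{0\}^{d-2}$, and for $v\in\Z^2$ define the cell $Q(v):=2rv+\{-r,\dots,r-1\}^d$. The points of $(2\N_0)^2$ are called \emph{nodes}. Let $S:=-2re_1+\Lambda_m$. We expose out-sets in stages and declare some nodes \emph{active}.

When a node $v$ becomes active, it receives a set $W_v$ of unexposed sites, with $Q(v)\subset W_v\subset Q(v)\cup Q(v-e_i)$ for some $i\in\{1,2\}$. It also receives a set $H_v$ of edges generated by exposed sites. With $H_v$ regarded as deterministic, they satisfy
\begin{equation}\label{eq:promise}
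\P_\nu\big(S\rs2rv+\Lambda_{r/2}\text{ in }\omega_{W_v}\cup H_v\big)\ge1-\delta_1\,.
\end{equation}
At the start only $o$ is active, with $W_o:=Q(-e_1)\cup Q(o)$ and $H_o:=\emptyset$. Here~\eqref{eq:promise} follows from~\eqref{eq:finite}.

Active nodes are processed once each, in order of increasing $\ell^1$-norm. To process $v$, we expose $W_v$. Then, for $i=1,2$, we try to activate $v+2e_i$ if it is not yet active. This attempt exposes sites of $Q(v+e_i)$ only. So $W_v$ and the cells $Q(v+e_i)$ and $Q(v+2e_i)$ are all unexposed when the processing of $v$ begins. We condition on the past up to that moment and show that each attempt succeeds with probability at least $1-3\alpha$.

\emph{Step 3: Entering the next cell.} We describe the attempt for $w:=v+2e_1$. Shift coordinates so that $Q:=Q(v+e_1)$ becomes $\{-r,\dots,r-1\}^d$, and write $x=(x_1,\bar x)$. Let
\[
V:=\{x\colon-11r/4\le x_1\le3r/4,\ \|\bar x\|_\infty\le3r/4\}\qquad\text{and}\qquad\Gamma:=V\cap Q\,.
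\]
The edges of $H_v$ are generated outside $Q(v)\cup Q$. Their endpoints are therefore at distance at least $s/4\ge|V|^{1/(2d)}$ from $V$. We apply Theorem~\ref{thm:glue} with $B=-2re_1+\Lambda_{r/2}$ and $W=W_v\cup\Gamma$. By~\eqref{eq:promise}, and~\eqref{eq:finite} with $y=o$,
\begin{equation}\label{eq:enter}
\P_\nu\big(S\rs\Lambda_{s/4}\text{ in }\omega_{W_v\cup\Gamma}\cup H_v\big)\ge1-2\alpha\,.
\end{equation}

\emph{Step 4: Restoring the error bound.} Define
\[
\Gamma_j:=\{x\in\Gamma\colon x_1<-r+2js\}\,,\qquad B_j:=\{x\colon x_1=-r+(2j+1)s,\ \|\bar x\|_\infty\le3r/4+1\}\,.
\]
For $0\le j<K$ let $\mathcal E_j$ be the event that $S\rs B_j$ in $\omega_{W_v\cup\Gamma_{j+1}}\cup H_v$.

The event in~\eqref{eq:enter} implies every $\mathcal E_j$. To see this, let $\Sigma$ be the set of $x\in\Gamma+\Lambda_1$ with $x_1>-r+(2j+1)s$. It contains $\Lambda_{s/4}$ and $\Gamma\setminus\Gamma_{j+1}$. An edge of $\omega_{W_v\cup\Gamma}\cup H_v$ with an endpoint in $\Sigma$ is generated in $\Gamma$, so its other endpoint lies in $\Sigma\cup B_j$. A path from $S$ therefore visits $B_j$ before it visits $\Sigma$.

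Let $q_j$ be the conditional probability of $\mathcal E_j$ given the out-sets in $W_v\cup\Gamma_j$. We expose $\Gamma_0=\emptyset,\Gamma_1,\Gamma_2,\dots$ in turn and stop at the first $j<K$ with $q_j\ge1-\delta_2$. The attempt fails if there is no such $j$. The event $\mathcal E_j$ is determined once $\Gamma_{j+1}$ is exposed. By successive conditioning, the probability that all $\mathcal E_j$ occur and all $q_j$ are below $1-\delta_2$ is at most $(1-\delta_2)^K\le\alpha$. By~\eqref{eq:enter}, the attempt thus fails with probability at most $3\alpha$.

If we stop at $j$, we activate $w$ with $W_w:=(Q\setminus\Gamma_j)\cup Q(w)$ and $H_w:=H_v\cup\omega_{W_v\cup\Gamma_j}$. To check~\eqref{eq:promise} for $w$, let
\[
V':=\{x\colon-r+2js+s/2\le x_1\le23r/8,\ \|\bar x\|_\infty\le7r/8\}\subset W_w\,.
\]
The endpoints of the edges of $H_w$ are at distance at least $s/4\ge|V'|^{1/(2d)}$ from $V'$. For $x\in B_j+\Lambda_R$ we have $[x,2re_1]+\Lambda_{s/4}\subset V'$. Since $q_j\ge1-\delta_2$, Theorem~\ref{thm:glue} applies to $B_j$, $V'$, $W_w$ and $H_w$, with error $\delta_1/2$. Together with~\eqref{eq:finite} it gives~\eqref{eq:promise}.

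\emph{Step 5: Conclusion.} Given the past, processing a node leaves both of its successors active with probability at least $1-6\alpha$. So the set of active nodes stochastically dominates the cluster of the origin in the oriented percolation of Step~1.

If $v$ is active, then by~\eqref{eq:promise} the cluster of $S$ in $H_v$ comes within distance one of $W_v$. In particular it meets $2rv+\Lambda_{4r}$. With probability at least $2/3$ there are infinitely many active nodes, and then the exposed sites generate an infinite cluster of $S$. This cluster lies in a translate of $\N_0^2\times\{-r-1,\dots,r+1\}^{d-2}$, and K\"onig's lemma provides the required path.
\end{proof}

We record for later use that Step~5 also gives
\begin{equation}\label{eq:twopoint}
\P_\mu\big(\Lambda_{4r}\rs4rk(e_1+e_2)+\Lambda_{4r}\big)\ge2/3\qquad\text{for all }k\in\N\,.
\end{equation}

\subsection{The critical point of the $2dp$-neighbor graph}\label{sec:final}
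Theorem~\ref{thm:open} applies when $1<2dp<2$. We must therefore exclude that the critical graph is the $2$-neighbor graph. This needs slightly more than the percolation of that graph, which was proved in~\cite{CHJK24,LXZ26}.

\begin{lemma}\label{lem:strict}
For all $d\ge2$ we have $p^\rU_{\rm c}(d)\le p^\rD_{\rm c}(d)<1/d$.
\end{lemma}
\begin{proof}
The first inequality is clear, and $p_{\rm c}^\rD(2)<1/2$ is~\cite[Theorem~2.3]{CHJK24}. For $d\ge3$, let every vertex draw two independent uniform arrows, which may coincide. This \emph{two-arrow model} is the directed $2dp$-neighbor graph with $2dp=2-1/(2d)$. It suffices to show that it percolates.

We use a variant of Kuulasmaa's comparison~\cite{Kuu82}; see also~\cite{BJK25}. For an exchangeable law on $n$ neighbors, let $z(k)$ be the probability that the out-set lies in a given set of size $k$. Suppose that two such laws satisfy $z(k)\le z'(k)<1$ for $1\le k\le n-1$, and that the second percolates. Then so does the first.

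Indeed, fix all out-sets except that of a site $x\ne o$, and consider the event that $o$ reaches the complement of a given box. If it depends on $A_x$, then it has the form $\{A_x\cap E\ne\emptyset\}$ with $E$ nonempty. Also $E\ne\calN_x$, since $E$ cannot contain a neighbor from which $o$ first reaches $x$. So changing the law at $x$ from the second to the first does not decrease the probability of the event. We do this at all sites other than $o$. At $o$ it is enough, by symmetry and a union bound, that the out-set is nonempty with positive probability.

Now project the two-arrow model along the last coordinate, as in~\cite{LXZ26}. When a vertical line is entered for the first time, follow upward arrows from the entrance as far as possible, and likewise downward arrows. Collect the horizontal directions of the arrows at all visited vertices. Each line is used only once. The projected exploration is therefore that of an exchangeable local law on $\Z^{d-1}$, with $n=2d-2$ neighbors, and if it percolates then so does the two-arrow model on $\Z^d$.

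Fix $k$ horizontal directions. Let $b$ be the probability that an upward run, started just above the entrance, collects no other direction. Conditioning on its first vertex gives $(n+2)^2b=(k+1)^2+(2k+3)b$. Conditioning next on the arrows at the entrance, we obtain
\[
b=\frac{(k+1)^2}{(n+2)^2-2k-3}\,,\qquad z(k)=\frac{k^2+2(2k+1)b+2b^2}{(n+2)^2}\,.
\]

For $d=3$ we have $n=4$, and
\[
z(3)=\frac{13121}{26244}<\frac12\,,\qquad z(2)<0.21<\frac14\,,\qquad z(1)<0.06<\frac18\,.
\]
Independent arrows of probability $p'$ on $\Z^2$ have $z'(k)=(1-p')^{4-k}$, so the comparison applies for some $p'>1/2$. The forward cluster of that model has the law of a Bernoulli bond cluster, so it percolates~\cite{Kes80}.

For $d\ge4$ we have $n\ge6$. For $1\le k\le n$ we then have $b\le(k+1)^2/(n+1)^2\le1$ and $(k+1)^3/k^2\le(n+1)^3/n^2$. Hence
\[
(n+2)^2z(k)\le k^2+\frac{4(k+1)^3}{(n+1)^2}\le k^2+\frac{4(n+1)k^2}{n^2}=(n+2)^2\,\frac{k^2}{n^2}\,.
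\]
The two-arrow model on $\Z^{d-1}$ has $z'(k)=k^2/n^2$, so the lemma follows by induction on $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The undirected $1$-neighbor graph does not percolate~\cite{JKLT}, so $\theta^*_d(p)>0$ implies $p>1/(2d)$. For $p\in(1/(2d),1/d)$ the local laws are admissible, have a common support and depend continuously on $p$.

\emph{Part (i) for $*\in\{\rD,\rU\}$.} Suppose that $\theta_d^*(p^*_{\rm c}(d))>0$. By Lemma~\ref{lem:strict}, $p^*_{\rm c}(d)$ then lies in $(1/(2d),1/d)$. Theorem~\ref{thm:open} gives percolation at some smaller parameter, a contradiction.

\emph{Part (iii), and Part (i) for $*=\rS$.} Let $p\in(p^\rD_{\rm c}(d),1/d)$, and let $\mu$ be its local law. Take $r$ as in~\eqref{eq:twopoint}, and let $z:=4rk(e_1+e_2)$ with $k\ge3$. Put $Q:=\{-4r,\dots,4r+1\}^d$ and $Q':=z+Q$. By~\eqref{eq:twopoint} and the symmetry $x\mapsto z-x$, with probability at least $1/3$ we have both $Q\rs Q'$ and $Q'\rs Q$. In that case there are vertices $y,y'\notin Q\cup Q'$, adjacent to $Q$ and $Q'$ respectively, such that $y\rs Q'$ and $y'\rs Q$ in $\omega_{\Z^d\setminus(Q\cup Q')}$.

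Condition on the out-sets outside $Q\cup Q'$, and assume that such $y,y'$ exist. Each of the two boxes has a Hamiltonian cycle, because its side length is even. Prescribe for each vertex of the boxes an out-set of size two that contains its successor on the cycle. Use the second arrow of a neighbor of $y$ in $Q$ for $y$, and that of a neighbor of $y'$ in $Q'$ for $y'$. Then $o\rs z$ and $z\rs o$.

So $z$ lies in the strong cluster of $o$ with probability at least $\kappa(\mu)^{2|Q|}/3$, uniformly in $k$. With at least this probability it happens for infinitely many $k$. Hence $\theta^\rS_d(p)>0$. Since $\theta^\rS_d\le\theta^\rD_d$, both remaining claims follow.

\emph{Part (ii).} For $*\in\{\rD,\rU\}$, the function $\theta_d^*$ is a decreasing limit of continuous nondecreasing functions, so it is right-continuous. By~(i) it vanishes on $[0,p^*_{\rm c}(d)]$. Continuity of $\theta^\rU_d$ on $(p^\rU_{\rm c}(d),1]$ is~\cite[Theorem~2.2(i)]{CHJK26}. It remains to prove that $\theta^\rD_d$ is left-continuous at $p>p^\rD_{\rm c}(d)$.

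We use the monotone coupling of~\cite{CHJK24}. Each vertex $x$ orders its neighbors uniformly and draws a uniform $U_x\in[0,1)$. Its $j$-th arrow is open at level $p$ if $j-1+U_x<2dp$. A finite path that is open at level $p$ is then open at some smaller level.

Fix $p_1$ with $p^\rD_{\rm c}(d)<p_1<\min\{p,1/d\}$. By Theorem~\ref{thm:open}, with positive probability the half-space $\{x_1\ge0\}$ contains an infinite self-avoiding path that is open at level $p_1$. Restart this path at a vertex with the smallest first coordinate. By translation invariance, there is a probability $c_0>0$ of such a path in $\{x_1\ge0\}$ that starts at $o$.

Let $\mathcal E$ be the event that $o$ reaches, at level $p$, a vertex whose forward cluster at level $p_1$ is infinite. Suppose that the forward cluster of $o$ at level $p$ is infinite. Then, for every $n$, the arrows of the sites in $\Lambda_n$ lead from $o$ to a vertex on the boundary of a coordinate half-space disjoint from $\Lambda_n$. So the conditional probability of $\mathcal E$, given the variables in $\Lambda_n$, is at least $c_0$ for every $n$. By L\'evy's zero--one law, $\mathcal E$ occurs almost surely whenever $o$ percolates at level $p$. On $\mathcal E$ the origin percolates at some level below $p$. Therefore $\theta^\rD_d(p)\le\lim_{p'\uparrow p}\theta^\rD_d(p')$, and the reverse inequality holds by monotonicity.
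\end{proof}

\end{document}
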